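# Lagrangian knots in $\mathbb C^4$ and $\mathbb C^5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed Lagrangian submanifolds of $\mathbb C^n$ that are formally Lagrangian isotopic but not Lagrangian isotopic. In $\mathbb C^4$ we find two such monotone copies of $S^1\times S^3$. In $\mathbb C^5$ we find infinitely many monotone copies of the product of the Klein bottle with $S^3$. As a consequence, the $h$-principle for Lagrangian isotopies in $\mathbb C^n$ fails for every $n\ge4$.

## 1. Introduction

The problem of Lagrangian knots goes back to Arnold [Ar]. For Euclidean space it asks:

*When can two closed Lagrangian submanifolds of $\mathbb C^n$ be joined by a path of Lagrangian submanifolds?*

The following is known; see [PS] for a survey.

- All Lagrangian tori in $\mathbb C^2$ are Lagrangian isotopic (Dimitroglou Rizell, Goodman, Ivrii [DGI]).
- There are Lagrangian embeddings of $S^1\times S^{n-1}$ with different Maslov classes (Polterovich [Po]; Ekholm, Eliashberg, Murphy, Smith [EEMS]). Lagrangian embeddings of this manifold are classified up to smooth isotopy (Borrelli [Bo]; Dimitroglou Rizell, Evans [DE]; Nemirovski [Ne]).
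- Fano polytopes give monotone Lagrangians that are smoothly isotopic and have different minimal Maslov numbers (Oganesyan [Og1]).
- Monotone Lagrangians with equal minimal Maslov numbers need not be Hamiltonian isotopic (Chekanov [Ch], Auroux [Au2], Oganesyan [Og2]). The invariants used there are not preserved by Lagrangian isotopy. For instance, the Chekanov torus is Lagrangian isotopic to the Clifford torus.

The obstructions to Lagrangian isotopy in this list are homotopy-theoretic. They depend only on the *formal* Lagrangian isotopy class, which records the smooth embedding together with the Gauss map (see Section 2). Seidel [Se] found knots invisible to such invariants in certain symplectic four-manifolds. His proof uses Floer homology of pairs of Lagrangian spheres, which has no counterpart in $\mathbb C^n$, where compact sets are displaceable. We have not found in the literature an answer to the following question:

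*Can two closed Lagrangian submanifolds of $\mathbb C^n$ be formally Lagrangian isotopic without being Lagrangian isotopic?*

We show that this happens already for $S^1\times S^3$.

**Theorem 1.1.** *There are Lagrangian embeddings $i_0,i_1:S^1\times S^3\to\mathbb C^4$, with images $L_0,L_1$, such that:*

- *both are monotone, with minimal Maslov number $2$ and the same area class;*
- *$i_0$ and $i_1$ are formally Lagrangian isotopic;*
- *for every $\delta>0$, the submanifolds $L_0,L_1$ are isotopic through $\delta$-Lagrangian submanifolds;*
- *$L_0$ and $L_1$ are not Lagrangian isotopic.*

In the next dimension a single formal class contains infinitely many knots. Let $K$ be the Klein bottle.

**Theorem 1.2.** *There are infinitely many monotone Lagrangian embeddings $K\times S^3\to\mathbb C^5$ that are pairwise formally Lagrangian isotopic and whose images are pairwise not Lagrangian isotopic.*

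Theorem 1.1 is a case of a general statement about circle bundles.

**Theorem 1.3.** *Let $B$ be a closed connected manifold of dimension $n-2$. Let $\xi\to B$ be a Hermitian line bundle with unit circle bundle $P$. Suppose that $b_1(P)=0$ and that $(TB\otimes\mathbb C)\oplus\xi\oplus\xi^{-1}$ is trivial. Then there are two Lagrangian embeddings $S^1\times P\to\mathbb C^n$ with the four properties of Theorem 1.1.*

This applies to $S^1\times L(e,1)$ in $\mathbb C^4$ for each lens space $L(e,1)$, and to $S^1\times S^3\times S^{n-4}$ in $\mathbb C^n$ for $n\ge6$.

**Corollary 1.4.** *For every $n\ge4$ there are closed monotone Lagrangian submanifolds of $\mathbb C^n$ that are formally Lagrangian isotopic and not Lagrangian isotopic.*

Counts of holomorphic discs usually fail to be invariants of Lagrangian isotopy, because an isotopy can destroy monotonicity. This cannot happen when $b_1=1$. We therefore take Clifford and Chekanov tori in $\mathbb C^2$ and spread them over an isotropic base, twisting the family so that only one rational homology class of loops survives. The twist is a Hopf bundle in Theorem 1.1 and a binary dihedral monodromy in Theorem 1.2.

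The description of the two tori and the count of their discs are due to Eliashberg and Polterovich [EP]; see also [Au1]. Building Lagrangians in the normal bundle of an isotropic submanifold is a classical method [ALP].

Our method says nothing about tori, and we have no example in $\mathbb C^3$. We also leave open the question:

*Does some formal class of embeddings $S^1\times S^3\to\mathbb C^4$ contain infinitely many Lagrangian isotopy classes?*

## 2. Preliminary definitions and results

Write $\omega=d\lambda$ for the standard symplectic form on $\mathbb C^n$. A Lagrangian embedding $f:L\to\mathbb C^n$ has an *area class* $[f^*\lambda]\in H^1(L;\mathbb R)$ and a *Maslov class* $\mu\in H^1(L;\mathbb Z)$. It is *monotone* if the area class is a positive multiple of $\mu$.

The *Gauss map* of $f$ is the trivialization $TL\otimes\mathbb C\to\mathbb C^n$ induced by $df$. The inclusion of Lagrangian monomorphisms $TL\to\mathbb C^n$ into totally real ones is a homotopy equivalence. So homotopy classes of Lagrangian monomorphisms are the same as homotopy classes of trivializations of $TL\otimes\mathbb C$. The group $[L,U(n)]$ acts on these freely and transitively.

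**Definition.** Two Lagrangian submanifolds are *Lagrangian isotopic* if they are the images of the endpoints of a path of Lagrangian embeddings. No parametrization is prescribed.

**Definition.** Lagrangian embeddings $f_0,f_1$ are *formally Lagrangian isotopic* if there is a smooth isotopy $f_s$ between them with the following property. In the space of monomorphisms $TL\to\mathbb C^n$, the path $df_s$ is homotopic, with fixed endpoints, to a path of Lagrangian monomorphisms.

**Definition.** An $n$-dimensional submanifold is *$\delta$-Lagrangian* if the restriction of $\omega$ to each tangent space has norm less than $\delta$.

For small $\delta$, such submanifolds are totally real. Hence a $\delta$-Lagrangian isotopy between Lagrangian embeddings is then a formal Lagrangian isotopy.

The next statement combines Gromov's $h$-principle for subcritical isotropic embeddings (see [EM]) with Weinstein's isotropic neighbourhood theorem [We].

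**Theorem 2.1.** *Let $B$ be a closed isotropic submanifold, of dimension less than $n$, in a $2n$-dimensional symplectic manifold $E$. Let $\Phi$ be a symplectic trivialization of $TE|_B$. Then a neighbourhood of $B$ has a symplectic embedding into $\mathbb C^n$ whose differential along $B$ is homotopic to $\Phi$.*

**Lemma 2.2.** *Let $L\subset\mathbb C^n$ be a closed connected monotone Lagrangian with $b_1(L)=1$. If $L'$ is Lagrangian isotopic to $L$, then a compactly supported Hamiltonian diffeomorphism takes $L$ to $rL'$ for some $r>0$.*

*Proof.* Let $f_s$ be the isotopy. The Maslov class is constant in $s$ and spans $H^1(L;\mathbb R)$. So $[f_s^*\lambda]=\kappa_s\mu$ for a continuous function $\kappa_s$. There are no closed exact Lagrangians in $\mathbb C^n$ [Gr], so $\kappa_s>0$ for all $s$. The isotopy $(\kappa_0/\kappa_s)^{1/2}f_s$ has constant area class. It therefore extends to a compactly supported Hamiltonian isotopy. ∎

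## 3. Discs of Maslov index two

In this section $L\subset\mathbb C^n$ is a closed connected monotone Lagrangian and $n\ge3$. Almost complex structures tame $\omega$ and are standard outside a compact set. A *disc* is a nonconstant $J$-holomorphic map $(D,\partial D)\to(\mathbb C^n,L)$. Its class in $H_2(\mathbb C^n,L)=H_1(L)$ is the class of its boundary. By monotonicity every disc has positive Maslov index.

We use Lazzarini's decomposition [La]; see also [BC, §3.2]. For any disc $u$ there is a graph in $D$, containing $\partial D$, such that on each complementary region $u$ covers a simple disc $v_i$ with some multiplicity $m_i\ge1$. Moreover $[u]=\sum m_i[v_i]$. Thus discs of Maslov index $1$, which have least possible area, are simple. The same decomposition, applied to a pair of discs, shows that two discs of index $1$ whose images share an open piece have the same class.

**Definition.** We call $J$ *admissible* if there are no discs of index $1$ and all discs of index $2$ are regular.

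For admissible $J$, the discs of index $2$ with one boundary marked point form a closed $n$-manifold. Let $p\in L$ be a regular value of its evaluation map, and let $c\in\pi_1(L,p)$ satisfy $\mu(c)=2$. Define
$$\nu_{J,p}(c)\in\mathbb Z/2$$
as the number of discs with $u(1)=p$ and boundary loop in the class $c$. Discs are counted modulo automorphisms of $D$ fixing $1$.

**Proposition 3.1.** *Let $J_0,J_1$ be admissible, and let $p$ be a regular value for both. If the homology class $[c]$ is not divisible by $2$ in $H_1(L;\mathbb Z)$, then $\nu_{J_0,p}(c)=\nu_{J_1,p}(c)$.*

If $\mu$ takes only even values, the hypothesis is automatic and this is the familiar invariance statement [EP]. In Theorem 1.2 the minimal Maslov number is $1$. Discs of index $1$ may then appear along a path from $J_0$ to $J_1$, so we give the proof.

*Proof.* Choose a generic path $J_s$, $0\le s\le1$.

**1) Discs of index one.** For $\beta\in H_1(L)$ with $\mu(\beta)=1$, let $Y_\beta$ be the space of pairs $(s,u)$, where $u$ is a $J_s$-disc in the class $\beta$, taken modulo automorphisms fixing $1$. These discs are simple, cannot bubble, and do not exist for $s=0,1$. So $Y_\beta$ is a closed $n$-manifold, with a map
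$$e_\beta:Y_\beta\to L\times(0,1),\qquad e_\beta(s,u)=(u(1),s).$$
Only finitely many $Y_\beta$ are nonempty.

**2) Nodal discs.** Suppose that $\beta+\beta'=[c]$ and $\mu(\beta)=\mu(\beta')=1$. By hypothesis $\beta\ne\beta'$. Discs in these two classes are simple and share no open piece, so the standard transversality results apply to pairs of them [MS], [BC].

The fibre product $N_{\beta\beta'}$ of $e_\beta$ and $e_{\beta'}$ is therefore a closed manifold of dimension $n-1$. It parametrizes nodal discs. Those whose boundary passes through $p$ form a finite, transversely cut out set.

Requiring the node to be at $p$ gives dimension $-1$. Requiring a nodal disc through $p$ to have a second common boundary point of its two components gives dimension $2-n<0$. Hence neither occurs.

**3) The cobordism.** Let $\mathcal M$ be the space of pairs $(s,u)$, where $u$ is a $J_s$-disc with $u(1)=p$ and boundary in the class $c$, again modulo automorphisms fixing $1$.

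All these discs are simple. Otherwise, since $[c]$ is not divisible by $2$, the decomposition of $u$ would have exactly two regions. They would give discs of index $1$ in different classes. The two regions meet along an arc on which $u$ is nonconstant, so these discs would have infinitely many common boundary points. One of them would pass through $p$. This was excluded in step 2.

Thus $\mathcal M$ is a $1$-manifold. By Gromov compactness and gluing ([BC, §4], [FOOO, §7.1]), it has a compactification whose boundary consists of:

- the discs counted by $\nu_{J_0,p}(c)$ and $\nu_{J_1,p}(c)$;
- the nodal discs through $p$ whose boundary loop, based at $p$, lies in the class $c$.

**4) The number of these nodal discs is even.** Let $\mathcal LL$ be the free loop space. The group of automorphisms of $D$ fixing $1$ is contractible. We can therefore choose parametrizations of the boundary loops and lift $e_\beta$ to a map
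$$Y_\beta\to\mathcal LL\times(0,1).$$
Concatenation at the node gives a family of loops
$$\ell:N_{\beta\beta'}\times S^1\to L,$$
as in the loop product of Chas and Sullivan [CS]. For each unordered pair $\{\beta,\beta'\}$, we must count the points of $\ell^{-1}(p)$ at which the loop, based at that point, has class $c$.

Now forget holomorphicity. Homotope the map from $Y_\beta$ into $\mathcal LL\times(0,\frac12)$, and the map from $Y_{\beta'}$ into $\mathcal LL\times(\frac12,1)$. For generic homotopies, the fibre products over $L\times(0,1)$ form a compact $n$-manifold $Z$ with $\partial Z=N_{\beta\beta'}$.

Concatenation extends $\ell$ to $Z\times S^1$. Perturb the extension, relative to the boundary, to be transverse to $p$. The preimage of $p$ is then a compact $1$-manifold, along which the based homotopy class of the loop is locally constant. The part labelled by $c$ has an even number of boundary points, and these are the points we had to count.

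Steps 3 and 4 prove the proposition. ∎

Admissibility is preserved by dilations and by compactly supported symplectomorphisms. Together with Lemma 2.2 this gives:

**Corollary 3.2.** *Let $L,L'$ be Lagrangian isotopic monotone Lagrangians with $b_1=1$, and let $J,J'$ be admissible for $L,L'$ respectively. Then there are regular values $p,p'$ and an isomorphism $\varphi:\pi_1(L,p)\to\pi_1(L',p')$ that preserves $\mu$ and satisfies*
$$\nu_{J,p}(c)=\nu_{J',p'}(\varphi(c))$$
*whenever $\mu(c)=2$ and $[c]$ is not divisible by $2$.*

## 4. Torus bundles over isotropic submanifolds

### The tori

On $\mathbb C^2$ put
$$H=\tfrac12\big(|z_1|^2-|z_2|^2\big),\qquad w=z_1z_2,\qquad \lambda_0=\tfrac12\sum(x_k\,dy_k-y_k\,dx_k).$$
The map $(H,w):\mathbb C^2\setminus0\to(\mathbb R\times\mathbb C)\setminus0$ is a principal bundle for the circle action $(e^{it}z_1,e^{-it}z_2)$. Let $X=(iz_1,-iz_2)$ be the generator of this action.

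Let $\Gamma\subset\mathbb C$ be a smooth embedded loop and let $a\in\mathbb R$. If $a=0$, assume that $0\notin\Gamma$. Then
$$T_{a,\Gamma}=\{H=a,\ w\in\Gamma\}$$
is a torus. It is Lagrangian, being a union of orbits of $X$ in a level set of $H$. Write $T_\Gamma=T_{0,\Gamma}$, and let $\Delta$ be the disc bounded by $\Gamma$.

**Lemma 4.1** (cf. [EP], [Au1]). *Let a loop in $T_\Gamma$ project to $\Gamma$ with degree $d$. Then it has Maslov index $2d$ and area $dA(\Gamma)$, where*
$$A(\Gamma)=\int_\Delta\frac{dx\,dy}{2|w|}>0.$$
*For the standard complex structure, each point of $T_\Gamma$ lies on exactly one disc of index $2$ if $0\notin\Delta$, and on exactly two if $0\in\Delta$. These discs are regular.*

*Proof.* On $T_\Gamma$ we have $\lambda_0=\frac12|w|\,d\arg w$, which gives the area. The identity $dz_1\wedge dz_2(X,\cdot)=i\,dw$ gives the Maslov index.

Let $u=(z_1,z_2)$ be a disc of index $2$. By the argument principle, $f=z_1z_2$ is a biholomorphism $D\to\Delta$.

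If $0\notin\Delta$, then $z_1/z_2$ is holomorphic, nowhere zero, and of modulus $1$ on $\partial D$. So it is constant, and
$$u=\big(e^{i\alpha}\sqrt f,\ e^{-i\alpha}\sqrt f\big).$$
If $0\in\Delta$, reparametrize so that $f(\zeta)=\zeta g(\zeta)$ with $g$ nowhere zero. Exactly one coordinate vanishes at $\zeta=0$, and the same argument gives
$$u=\big(e^{i\alpha}\zeta\sqrt g,\ e^{-i\alpha}\sqrt g\big)\quad\text{or}\quad u=\big(e^{i\alpha}\sqrt g,\ e^{-i\alpha}\zeta\sqrt g\big).$$
Each of these families has exactly one member through a given point of $T_\Gamma$.

In all cases $u$ avoids the origin. So $X\circ u$ spans a holomorphic line subbundle of $u^*T\mathbb C^2$, with Maslov index $0$. The quotient line bundle has index $2$. The Cauchy–Riemann operator is surjective on both, so $u$ is regular. ∎

### The bundles

Let $G\subset SU(2)$ be either the circle above or a finite subgroup. Let $P\to B$ be a principal $G$-bundle, where $P$ is closed and connected and $\dim B=n-2$. Put $V=P\times_G\mathbb C^2$, and assume that we are given a trivialization
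$$\Phi:(TB\otimes\mathbb C)\oplus V\to\mathbb C^n.$$

Let $\widehat P$ be the pullback of $P$ to $T^*B$, and put
$$E=\widehat P\times_G\mathbb C^2,\qquad\pi:E\to T^*B.$$
If $G$ is the circle, let $\theta$ be a connection form on $P$, with curvature $F=d\theta$. If $G$ is finite, put $\theta=0$ and $F=0$.

The form $\lambda_{\rm can}+\lambda_0+H\theta$ on $\widehat P\times\mathbb C^2$ is $G$-invariant and vanishes along the orbits. It descends to $E$, and its differential is
$$\Omega=d\lambda_{\rm can}+d\lambda_0+dH\wedge\theta+HF.\tag{4.1}$$
Along the zero section $B\subset E$ this form equals $d\lambda_{\rm can}\oplus d\lambda_0$. So $\Omega$ is symplectic near $B$, and $B$ is isotropic.

Choose a compatible almost complex structure $J_B$ on $T^*B$. The connection splits $TE$ into horizontal and vertical parts. Let $J$ be the lift of $J_B$ on the horizontal part and multiplication by $i$ on the vertical part. Then $\pi$ is holomorphic, its fibres are standard copies of $\mathbb C^2$, and $J$ tames $\Omega$ near $B$.

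Apply Theorem 2.1 with the trivialization $\Phi$, and shrink the neighbourhood if necessary. We obtain a relatively compact tubular neighbourhood $U$ of $B$, symplectically embedded in $\mathbb C^n$, such that $J|_U$ extends to a tame structure on $\mathbb C^n$ that is standard at infinity. We fix $U$ and this extension, still denoted $J$.

For a $G$-invariant torus $T_{a,\Gamma}$ put
$$L_{a,\Gamma}=P\times_GT_{a,\Gamma}\subset E|_B.$$
This is a closed $n$-manifold. It lies in $U\subset\mathbb C^n$ when $a$ is small and $\Gamma$ is close to the origin. By (4.1),
$$\omega|_{L_{a,\Gamma}}=aF.\tag{4.2}$$
In particular $L_\Gamma:=L_{0,\Gamma}$ is Lagrangian.

**Proposition 4.2.** *Suppose that $b_1(L_\Gamma)=1$. For all small $\varepsilon>0$, the Lagrangian $L_{\varepsilon\Gamma}\subset\mathbb C^n$ is monotone and $J$ is admissible for it. Its discs of index $2$ are exactly the discs of Lemma 4.1 in the fibres of $\pi$ over points of $B$.*

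*Proof.* A fibre disc from Lemma 4.1 has Maslov index $2$ in $\mathbb C^n$, and its area is $\varepsilon A(\Gamma)>0$. Since $b_1=1$, the Lagrangian is monotone. So every disc of index at most $2$ has area at most $\varepsilon A(\Gamma)$.

Fix neighbourhoods $B\subset U''\Subset U'\Subset U$. A disc with boundary in $U''$ that leaves $U$ must meet $\partial U'$. By the monotonicity lemma for holomorphic curves, its area is then at least a positive constant independent of $\varepsilon$. Hence, for small $\varepsilon$, every disc $u$ of index at most $2$ lies in $U$.

The projection $\pi\circ u$ is a $J_B$-holomorphic map with boundary on the zero section of $T^*B$. It has zero area, so it is a constant $b\in B$. Thus $u$ is a disc in the fibre $\mathbb C^2$ with boundary on $T_{\varepsilon\Gamma}$. By Lemma 4.1 its index is even, so there are no discs of index $1$.

The linearized operator at $u$ preserves the vertical subbundle and is surjective there by Lemma 4.1. On the quotient it is the standard operator on the trivial bundle with fibre $T_b(T^*B)$ and constant boundary condition $T_bB$. That operator is also surjective. So $u$ is regular. ∎

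## 5. Proof of Theorems 1.1 and 1.3

Assume the hypotheses of Theorem 1.3. Take $G$ to be the circle, so that $V=\xi\oplus\xi^{-1}$. The circle bundle $T_{a,\Gamma}\to\Gamma$ is trivial, so
$$L_{a,\Gamma}\cong S^1\times P,\qquad b_1(L_{a,\Gamma})=1.$$

Choose loops $\Gamma_0,\Gamma_1\subset\mathbb C\setminus0$ with $A(\Gamma_0)=A(\Gamma_1)$, such that $\Gamma_1$ encloses the origin and $\Gamma_0$ does not. Scale both by the same small factor, so that Proposition 4.2 applies. Put
$$L_0=L_{\Gamma_0},\qquad L_1=L_{\Gamma_1}.$$

Both are monotone. A fibre loop of degree one over $\Gamma_k$ generates $H_1(L_k;\mathbb Z)$ modulo torsion. It has Maslov index $2$ and area $A(\Gamma_k)$. This proves the first property.

**Lemma 5.1.** *For every $\delta>0$ there is an isotopy from $L_0$ to $L_1$ through $\delta$-Lagrangian submanifolds.*

*Proof.* The map $(H,w)$ makes the complement of $B$ in $E|_B$ a fibre bundle over $(\mathbb R\times\mathbb C)\setminus0$. The submanifold $L_{a,\Gamma}$ is the preimage of the loop $\{a\}\times\Gamma$.

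Let $\Gamma_s$ be an isotopy from $\Gamma_0$ to $\Gamma_1$ in a small disc about the origin. It crosses the origin. For small $a>0$, move the loop in three stages:
$$\{0\}\times\Gamma_0\ \longrightarrow\ \{a\}\times\Gamma_0\ \longrightarrow\ \{a\}\times\Gamma_1\ \longrightarrow\ \{0\}\times\Gamma_1 .$$
In the middle stage use $\{a\}\times\Gamma_s$. These loops avoid the origin of $\mathbb R\times\mathbb C$, so their preimages form an isotopy of submanifolds of $U$. By (4.2), the restriction of $\omega$ to each of them has norm at most $Ca$, where $C$ does not depend on $a$. Take $a<\delta/C$. ∎

Choose a parametrization $i_0$ of $L_0$, and let $i_1$ be its endpoint under one such isotopy with $\delta$ small. Then $i_0$ and $i_1$ are formally Lagrangian isotopic. They have the same Maslov class, and hence the same area class.

**Lemma 5.2.** *$L_0$ and $L_1$ are not Lagrangian isotopic.*

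*Proof.* The Maslov classes take only even values, so no class of index $2$ is divisible by $2$. By Corollary 3.2, a Lagrangian isotopy would preserve the sum $\sum_c\nu_{J,p}(c)\in\mathbb Z/2$. By Proposition 4.2, exactly one disc of index $2$ passes through each point of $L_0$, and exactly two pass through each point of $L_1$. ∎

This proves Theorem 1.3.

Now take $B=S^2$ and let $\xi$ have degree $e\ge1$. The bundle $(TS^2\otimes\mathbb C)\oplus\xi\oplus\xi^{-1}$ has zero first Chern class, so it is trivial. Here $P=L(e,1)$. The case $e=1$, where $P=S^3$, is Theorem 1.1.

For $n\ge6$ take $B=S^2\times S^{n-4}$, with $\xi$ the Hopf bundle pulled back from $S^2$. The complexified tangent bundle of a sphere is trivial, so the hypotheses hold. Here $P=S^3\times S^{n-4}$. Together with Theorem 1.2, this proves Corollary 1.4.

**Remark.** The classical Lagrangian embeddings of $S^1\times S^3$ with minimal Maslov number $2$ are thin tubes [ALP]. One takes an isotropic $S^3$ with neighbourhood in $T^*S^3\times\mathbb C$, and multiplies it by a small circle. The proof of Proposition 4.2, with fibre $\mathbb C$, gives exactly one disc of index $2$ through each point of a tube. So $L_1$ is not Lagrangian isotopic to any thin tube, whatever the isotropic sphere.

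## 6. Proof of Theorem 1.2

Identify $S^3$ with $SU(2)$. For $m\ge1$, let $Q_m\subset SU(2)$ be the group of order $4m$ generated by
$$(z_1,z_2)\mapsto\big(e^{\pi i/m}z_1,\ e^{-\pi i/m}z_2\big),\qquad(z_1,z_2)\mapsto(-z_2,z_1).$$
We apply Section 4 with
$$G=Q_m,\qquad P=S^3,\qquad B=S^3/Q_m,\qquad n=5.$$

Trivialize $V=S^3\times_{Q_m}\mathbb C^2$ by $[q,z]\mapsto qz$. Trivialize $TB$ by the vector fields $X_1,X_2,X_3$ that generate the left action of $SU(2)$. Let $\Phi$ be the resulting trivialization of $(TB\otimes\mathbb C)\oplus V$.

Let $\Gamma$ be a small round circle centred at the origin; its radius may depend on $m$. Then $T=T_\Gamma$ is a product torus with equal radii, and $Q_m$ acts on it freely. Put
$$M_m=S^3\times_{Q_m}T\subset\mathbb C^5.$$

**Lemma 6.1.** *The Lagrangian $M_m$ is monotone and diffeomorphic to $K\times S^3$. There is a presentation*
$$\pi_1(M_m)=\langle t,v\mid tvt^{-1}=v^{-1}\rangle,\qquad\mu(t)=1,\quad\mu(v)=0,$$
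*in which the two discs of index $2$ through any point have boundary classes $t^2v^m$ and $t^2v^{-m}$.*

*Proof.* Use the arguments $(\theta_1,\theta_2)$ of $z_1,z_2$ as coordinates on the universal cover of $T$. The generators of $Q_m$ lift to
$$v(\theta_1,\theta_2)=\big(\theta_1+\tfrac\pi m,\ \theta_2-\tfrac\pi m\big),\qquad t(\theta_1,\theta_2)=(\theta_2+\pi,\ \theta_1).$$
Then $tvt^{-1}=v^{-1}$, and $t^2$ is translation by $(\pi,\pi)$. The translations by $(2\pi,0)$ and $(0,2\pi)$ are therefore $t^2v^m$ and $t^2v^{-m}$. Hence $t$ and $v$ generate $\pi_1(T/Q_m)$, and $T/Q_m$ is a Klein bottle.

The left action of $SU(2)$ on $M_m$ is free, with quotient $T/Q_m$. A principal $SU(2)$-bundle over a surface is trivial. So $M_m\cong K\times S^3$, and $b_1(M_m)=1$.

Now Proposition 4.2 applies. The discs of index $2$ are the two coordinate discs in the fibre, with boundary classes $t^2v^{\pm m}$. This pair of classes is invariant under conjugation, so the base point does not matter. Finally, $v$ is torsion in homology, so $\mu(v)=0$ and $\mu(t)=1$. ∎

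**Lemma 6.2.** *If $m\ne m'$ are odd, then $M_m$ and $M_{m'}$ are not Lagrangian isotopic.*

*Proof.* Suppose they are, and let $\varphi$ be the isomorphism given by Corollary 3.2. The element $t^2$ generates the centre and $v$ generates the kernel of $\mu$. Since $\varphi$ preserves $\mu$, we have $\varphi(t^2)=t^2$ and $\varphi(v)=v^{\pm1}$.

Put $c=t^2v^m$. Its class in $H_1=\mathbb Z\oplus\mathbb Z/2$ is $(2,1)$, which is not divisible by $2$. By Lemma 6.1, the count for $c$ on $M_m$ is $1$. The count for $\varphi(c)=t^2v^{\pm m}$ on $M_{m'}$ is $0$. This contradicts Corollary 3.2. ∎

It remains to find infinitely many odd $m$ with the same formal class. Identify $T/Q_m$ with $K$ so that the generators $t,v$ correspond. Choosing a section of the principal bundle gives an $SU(2)$-equivariant parametrization
$$f_m:K\times S^3\to M_m.$$

**Lemma 6.3.** *The Gauss maps of the embeddings $f_m$ lie in finitely many homotopy classes.*

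*Proof.* Two Gauss maps differ by an element of $[K\times S^3,U(5)]$. Pulling back the primitive generators of $H^*(U(5);\mathbb Q)$ defines a homomorphism with finite kernel
$$[K\times S^3,U(5)]\to H^{\rm odd}(K\times S^3;\mathbb Q).$$
The target is $H^1\oplus H^3$, because $H^5(K\times S^3;\mathbb Q)=0$. The $H^1$ component of the difference vanishes, since the Maslov classes agree. The $H^3$ component is detected on a single fibre $\{x\}\times S^3$.

We may take the image of this fibre to be $\{[q,z]:q\in SU(2)\}$ for some $z\in T$. Let $e_1,e_2$ be a basis of $T_zT$. Along the fibre, consider the frame
$$X_1,\ X_2,\ X_3,\ q_*e_1,\ q_*e_2$$
of $TM_m$. The trivialization $\Phi$ sends the first three vectors to constant vectors, and the last two to $qe_1,qe_2\in\mathbb C^2$. In this frame the Gauss map is therefore homotopic to $q\mapsto\operatorname{diag}(1,1,1,q)$, multiplied by a constant matrix.

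The product frame on $K\times S^3$ consists of $X_1,X_2,X_3$ and a fixed basis of $T_xK$. Since $f_m$ is equivariant, the two frames differ by a block triangular matrix with constant diagonal blocks. Such a matrix-valued function is homotopic to a constant. So the restriction of the Gauss map to the fibre is independent of $m$ up to homotopy, and the $H^3$ component vanishes too. ∎

**Lemma 6.4.** *Let $L$ be a closed connected nonorientable manifold of odd dimension $n\ge5$. The Lagrangian embeddings $L\to\mathbb C^n$ with Gauss map in a given homotopy class fall into finitely many formal Lagrangian isotopy classes.*

*Proof.* **1) There are finitely many smooth isotopy classes.** Let $C$ be the complement of the diagonal in $L\times L$. By Haefliger's theorem [Ha], smooth isotopy classes of embeddings $L\to\mathbb R^{2n}$ correspond to homotopy classes of maps $C\to S^{2n-1}$ that are equivariant for the flip and the antipodal map.

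The quotient $C/\mathbb Z_2$ is a connected open $2n$-manifold, so it has homotopy dimension at most $2n-1$. The antipodal map of $S^{2n-1}$ has degree $1$. By obstruction theory, these classes are enumerated by the finitely generated group $H^{2n-1}(C/\mathbb Z_2;\mathbb Z)$.

Consider the exact sequence with rational coefficients
$$H^{2n-1}(L\times L)\to H^{2n-1}(C)\to H^{2n}(L\times L,C).$$
The first group vanishes, because $H^n(L;\mathbb Q)=0$. The flip fixes the diagonal and acts by $-1$ on its normal bundle. By the Thom isomorphism it acts on the last group by $(-1)^n=-1$. So $H^{2n-1}(C;\mathbb Q)$ has no nonzero invariant element, and $H^{2n-1}(C/\mathbb Z_2;\mathbb Z)$ is finite.

**2) Each smooth class contains finitely many formal classes with the given Gauss map.** Let $\mathcal S$ be the space of monomorphisms $TL\to\mathbb R^{2n}$. It is the space of sections of a bundle whose fibre is homotopy equivalent to the Stiefel manifold $V_{2n,n}$.

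For odd $n$, this fibre is simply connected and has no rational homology in degrees $1,\dots,2n-2$. Its homotopy groups in degrees at most $n+1$ are therefore finite. By obstruction theory, each component of $\mathcal S$ has finite fundamental group.

Fix a Lagrangian embedding $f$ with Gauss map in the given class. Let $g$ be another one, smoothly isotopic to $f$. Choose a smooth isotopy from $f$ to $g$, and a path of Lagrangian monomorphisms from $df$ to $dg$. Together they define an element $\sigma(g)\in\pi_1(\mathcal S,df)$.

Suppose that $\sigma(g)=\sigma(g')$. Compose the chosen isotopies from $g$ to $f$ and from $f$ to $g'$. The differential of the composite is homotopic, with fixed endpoints, to the composite of the two Lagrangian paths. So $g$ and $g'$ are formally Lagrangian isotopic. Since $\sigma$ takes finitely many values, the lemma follows. ∎

By Lemmas 6.3 and 6.4, the embeddings $f_m$ lie in finitely many formal Lagrangian isotopy classes. One of these classes contains $f_m$ for infinitely many odd $m$. These embeddings are monotone by Lemma 6.1, and their images are pairwise not Lagrangian isotopic by Lemma 6.2. This proves Theorem 1.2. ∎
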